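\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\def\bC{\mathbb C}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\fg{\mathfrak g}
\def\fz{\mathfrak z}
\def\fc{\mathfrak c}
\def\tM{\widetilde M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ess}{Ess}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Alexander's theorem in arbitrary codimension]
{Alexander's theorem for CR manifolds\\ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact, connected, real-analytic generic submanifold of a Stein manifold, finitely nondegenerate and of finite type. We prove that every real-analytic CR mapping $M\to M$ of generic full rank is an automorphism. For hypersurfaces, results of this kind go back to Alexander, Pinchuk, and Bedford--Bell; here the codimension is arbitrary. The proof rests on a theorem of de Franchis type: the mappings of generic full rank from a fixed compact CR manifold of finite type onto $M$ are finite in number, up to automorphisms of finite coverings of $M$. If finite nondegeneracy is not assumed, we show that a self-map of generic full rank is still an unbranched covering.
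\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the global behavior of CR mappings between compact CR manifolds of arbitrary codimension. Our main result says that, under the standard nondegeneracy conditions, a compact generic submanifold of $\bC^N$ has no self-maps of generic full rank other than its automorphisms. We obtain it from a finiteness theorem for mappings between two different manifolds.

We first fix the terminology. All CR manifolds are taken to be connected, real-analytic, and of positive CR codimension. All CR mappings are real-analytic unless the contrary is stated. A submanifold $M$ of codimension $d$ in an $N$-dimensional complex manifold is \emph{generic} if it has local defining functions $\rho=(\rho_1,\ldots,\rho_d)$ with $\partial\rho_1\wedge\ldots\wedge\partial\rho_d\ne0$. Its complex tangent bundle $T^cM$ then has complex rank $n=N-d$, the \emph{CR dimension}. Every CR manifold is locally a generic submanifold of some $\bC^N$, and every CR mapping is locally the restriction of a holomorphic one.

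The manifold $M$ is of \emph{finite type} at $p$ if the sections of $T^cM$ and their iterated brackets span $T_pM$. It is \emph{finitely nondegenerate} at $p$ if the vectors
\[
L^\alpha\Big(\frac{\partial\rho_j}{\partial Z}\Big)(p),\qquad 1\le j\le d,\quad \alpha\in\mathbb N^n,
\]
span $\bC^N$, where $L_1,\ldots,L_n$ is a local basis of the $(0,1)$ vector fields on $M$. When no point is specified, such a condition is required at every point. Both conditions hold for Levi nondegenerate manifolds, but they also allow the rank of the Levi form to vary. A CR mapping $h\colon M\to M'$ between manifolds of equal CR dimension and equal codimension will be called \emph{dominant} if it has generic full rank, that is, if $dh$ is invertible at some point. The group of CR automorphisms of $M$ is denoted by $\Aut(M)$.

\begin{Thm}\label{t:alex}
Let $M$ be a compact generic submanifold of $\bC^N$, or of any Stein manifold, which is finitely nondegenerate and of finite type. Then every dominant CR mapping $f\colon M\to M$ is a CR automorphism.
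\end{Thm}

The prototype is Alexander's theorem \cite{A} that proper holomorphic self-maps of the ball in $\bC^N$, $N\ge2$, are automorphisms. Pinchuk \cite{P} extended it to strictly pseudoconvex domains, and Bedford and Bell \cite{BB} to pseudoconvex domains with real-analytic boundary. See Baouendi and Rothschild \cite{BR} for self-maps of compact hypersurfaces. In higher codimension, Tumanov and Henkin \cite{TH} treated the homogeneous manifolds that arise as Shilov boundaries of Siegel domains.

For general $M$ of higher codimension, as far as we know, only the local part of Theorem \ref{t:alex} was available. Ebenfelt and Rothschild \cite[Theorem 1.2]{ER} proved that a finite mapping defined on such an $M$ is a local biholomorphism. They asked whether generic full rank suffices, and Ebenfelt and Son \cite{ES} showed that it does. Thus $f$ is a covering, and what has to be proved is that it has one sheet. For a hypersurface one extends the covering over the domain bounded by $M$, which is a compact manifold with boundary. In higher codimension there is no such domain, and little is known about the topology of the hull of $M$. Nor does the conclusion follow from the topology or the local geometry of $M$. Indeed, $M$ may be a torus, and the theorem fails for nongeneric submanifolds that are locally equivalent to the sphere (see Section \ref{s:last}).

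We derive Theorem \ref{t:alex} from the following analogue of the finiteness theorems of de Franchis and of Kobayashi and Ochiai \cite{KO}. Its source manifold need be neither embeddable nor finitely nondegenerate, and the mappings may be branched. The \emph{degree} of a dominant mapping is the number of preimages of a regular value (see Lemma \ref{l:degree}).

\begin{Thm}\label{t:finite}
Let $M'$ be a compact generic submanifold of a Stein manifold, finitely nondegenerate and of finite type. Let $M$ be a compact CR manifold of finite type with the same CR dimension and codimension. Then there are finitely many finite coverings $\pi_i\colon M_i\to M'$ and CR mappings $g_i\colon M\to M_i$ such that every dominant CR mapping $h\colon M\to M'$ has the form
\[
h=\pi_i\circ a\circ g_i,\qquad a\in\Aut(M_i),
\]
for some $i$. In particular, the dominant CR mappings $M\to M'$ have bounded degree.
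\end{Thm}

We have not been able to remove finite nondegeneracy from Theorem \ref{t:alex}. Without it, CR mappings can branch, as $(z,w)\mapsto(z^2,w)$ does on $\im w=|z|^4$. Our next result shows that self-maps of compact manifolds nevertheless do not. Essential finiteness is recalled in Section \ref{s:cover}. It follows from finite nondegeneracy, and by a theorem of Diederich and Forn\ae ss \cite{DF} it holds for every compact real-analytic CR submanifold of a Stein manifold.

\begin{Thm}\label{t:cover}
Let $M$ be a compact CR manifold which is essentially finite and of finite type. Then every dominant CR mapping $M\to M$ is a local CR diffeomorphism, and hence a finite covering.
\end{Thm}

Our replacement for the domain bounded by a hypersurface is an a priori estimate for lifts of CR mappings to covering spaces, Theorem \ref{t:tight}. It has the following consequence, in which nothing is assumed about dimensions or ranks.

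\begin{Thm}\label{t:pi1}
Let $M$ be a compact CR manifold of finite type and $K$ a compact subset of a connected Stein manifold $X$. Then the CR mappings $M\to X$ with values in $K$ induce only finitely many homomorphisms $\pi_1(M)\to\pi_1(X)$, up to conjugation.
\end{Thm}

To prove Theorem \ref{t:finite}, we take for $X$ the envelope of holomorphy of a neighborhood of $M'$. The group $\pi_1(X)$ can be much smaller than $\pi_1(M')$. We show that it still carries the monodromy of the local infinitesimal automorphisms of $M'$. It follows that any sequence of dominant mappings has a subsequence whose germs at one point are joined by flows of vector fields that are monodromy invariant modulo the center. Such fields turn out to be complete, and their flows do not change the degree.

Several of the ideas have antecedents. Bounding the action on fundamental groups by a normal families argument is Pinchuk's method for domains \cite{P}. The monodromy of Killing fields and the algebraic nature of pseudogroups of local isometries are central in Gromov's theory of rigid geometric structures \cite{G}, and Lemma \ref{l:def} is a version of his Frobenius theorem. The continuation of locally defined structures to coverings of envelopes, which goes back to Kerner \cite{Ke}, was applied to strictly pseudoconvex hypersurfaces by Nemirovski and Shafikov \cite{NS}. The proof of Theorem \ref{t:cover} is in the spirit of \cite{BB}, with the essential type in place of the vanishing order of the Levi determinant. The local facts that we quote from \cite{ER}, \cite{ES}, \cite{KZ} are stated where they are used.

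The paper is organized in the following way. Section \ref{s:cover} draws the consequences of transversality that we need and contains the proof of Theorem \ref{t:cover}. Fundamental groups of Stein manifolds and of envelopes are the subject of Section \ref{s:stein}. In Section \ref{s:local} we prove the completeness result for infinitesimal automorphisms, and in Section \ref{s:main} the main finiteness statement. Section \ref{s:last} contains the remaining proofs, some examples, and two questions.

\section{Transversality, degree, and the absence of branching}\label{s:cover}

Let $M\subset\bC^N$ be generic and $p\in M$. In normal coordinates $(z,w)\in\bC^n\times\bC^d$ centered at $p$, the manifold is given by $w=Q(z,\bar z,\bar w)$. Let $I_p\subset\bC[[\chi]]$ be the ideal generated by the components of the Taylor coefficients of $Q(z,\chi,0)$ with respect to $z$. The \emph{essential type} of $M$ at $p$ is $\Ess_p(M)=\dim\bC[[\chi]]/I_p$, and $M$ is \emph{essentially finite} at $p$ if this number is finite (see \cite{BER}).

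Part (a) of the following theorem is the main result of \cite{ES}, in the equivalent form given by \cite[Theorem 5.3]{ER}. Part (b) follows from (a) by \cite[Lemma 6.2 and Proposition 6.3]{ER}.

\begin{Thm}[\cite{ER}, \cite{ES}]\label{t:trans}
Let $M,M'\subset\bC^N$ be generic submanifolds of the same dimension, with $M$ of finite type at $p$. Let $H\colon(\bC^N,p)\to(\bC^N,p')$ be a holomorphic germ with $H(M)\subset M'$ and $\Jac H\not\equiv0$.

{\rm (a)} $H$ is CR transversal: $dH$ induces an isomorphism from $T_pM/T^c_pM$ onto $T_{p'}M'/T^c_{p'}M'$.

{\rm (b)} If $M$ is essentially finite at $p$, then $H$ is finite and
\begin{equation}\label{e:ess}
\Ess_p(M)=\mult(H)\,\Ess_{p'}(M').
\end{equation}
\end{Thm}

\begin{Lem}\label{l:degree}
Let $h\colon M\to M'$ be a dominant CR mapping, where $M$ is compact and of finite type. Then all regular values of $h$ have the same number $\deg h\ge1$ of preimages. In particular, $h$ is surjective and $M'$ is compact.
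\end{Lem}

\begin{proof}
By analyticity, the critical set of $h$ is nowhere dense, so Theorem \ref{t:trans}(a) applies at every point. It gives an isomorphism $TM/T^cM\cong h^*(TM'/T^cM')$. Since $T^cM$ and $T^cM'$ are complex bundles, we obtain an isomorphism of the orientation bundle of $M$ with the pullback of that of $M'$. The signed number of preimages of a regular value is therefore defined and independent of the value. All the signs are positive, because $dh$ is complex linear on $T^cM$. Finally, $h(M)$ has interior points, so it contains a regular value.
\end{proof}

Counting preimages shows that the degree is multiplicative under composition. We also need a chain condition.

\begin{Lem}\label{l:chain}
A decreasing sequence $A_1\supset A_2\supset\ldots$ of closed real-analytic subsets of a compact real-analytic manifold is eventually constant.
\end{Lem}

\begin{proof}
We show by induction on $\dim S$ that $A_k\cap S$ is eventually constant for every subanalytic set $S$. After a finite partition, we may assume that $S$ is a connected analytic submanifold. Either $S$ is contained in every $A_k$, or some $A_k\cap S$ is a proper analytic subset of $S$. In the second case the induction hypothesis applies to that subset.
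\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cover}]
Put $E_j=\{p\in M:\Ess_p(M)\ge j\}$, and let $\mathfrak m$ be the maximal ideal of $\bC[[\chi]]$. By Nakayama's lemma, $p\in E_j$ if and only if
\[
\dim\bC[[\chi]]/(I_p+\mathfrak m^j)\ge j.
\]
Locally, normal coordinates can be chosen to depend real-analytically on $p$. This inequality then amounts to the vanishing of a family of minors that are real-analytic in $p$. Hence $E_j$ is a closed real-analytic subset of $M$.

Let $f\colon M\to M$ be dominant. By \eqref{e:ess} we have $f^{-1}(E_j)\subset E_j$, so the sets $f^{-k}(E_j)$ decrease with $k$. By Lemma \ref{l:chain},
\[
f^{-k}(E_j)=f^{-k}(f^{-1}(E_j))
\]
for some $k$. As $f^k$ is surjective, $E_j=f^{-1}(E_j)$. This holds for every $j$, so $\Ess_{f(p)}(M)=\Ess_p(M)$ for all $p$. By \eqref{e:ess}, the holomorphic extension of $f$ has multiplicity one at every point, and is thus locally biholomorphic.
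\end{proof}

\section{CR mappings and fundamental groups of Stein manifolds}\label{s:stein}

Let $M$ be a compact CR manifold of finite type. We write $\tM$ for its universal covering and $\Gamma$ for the group of deck transformations. Integrals over $\tM$ refer to a Riemannian metric lifted from $M$. Let $X$ be a connected Stein manifold, with universal covering $\widehat X$ and deck group $G$. The preimage in $\widehat X$ of a set $K\subset X$ is denoted by $\widehat K$. A lift $\hat h\colon\tM\to\widehat X$ of a mapping $h\colon M\to X$ determines a homomorphism $\hat h_*\colon\Gamma\to G$ by $\hat h\circ\gamma=\hat h_*(\gamma)\circ\hat h$.

\begin{Thm}\label{t:tight}
Let $K\subset X$ be compact, and let $\mathcal H$ be the set of CR mappings $M\to X$ with values in $K$. There exist a smooth function $\varrho\ge0$ on $\widehat X$, proper on $\widehat K$, and a choice of lift $\hat h$ for each $h\in\mathcal H$, such that the following hold.

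{\rm (a)} $\sup_{h\in\mathcal H}\int_B\varrho\circ\hat h<\infty$ for every relatively compact open set $B\subset\tM$.

{\rm (b)} The homomorphisms $\hat h_*$, $h\in\mathcal H$, are finite in number.
\end{Thm}

\begin{proof}
\emph{The function $\varrho$.} Realize $X$ as a closed submanifold of some $\bC^m$, and choose $R$ so that $K$ lies in the compact set $L=X\cap\{|z|\le R\}$. The countable group $G$ admits a function $|\cdot|\ge0$ with finite sublevel sets such that $|g^{-1}|=|g|$ and $|gg'|\le|g|+|g'|$. Choose a smooth function $\theta\ge0$ on $\widehat X$, with compact support $S$, such that $\sum_g\theta\circ g^{-1}=1$ near $\widehat L$. Set
\[
\varrho=\sum_{g\in G}|g|\;\theta\circ g^{-1}.
\]
Near a point of $\widehat L\cap gS$ we have $\varrho-|g|=\sum_{g'}(|g'|-|g|)\,\theta\circ g'^{-1}$. Only those $g'$ with $g^{-1}g'S\cap S\ne\emptyset$ contribute, and this confines $g^{-1}g'$ to a finite set. Hence there is a constant $C_0$ such that, in the metric induced from $\bC^m$,
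\begin{equation}\label{e:rho1}
\big|\varrho-|g|\big|\le C_0,\quad |d\varrho|\le C_0,\quad
i\partial\bar\partial\varrho\le C_0\,i\partial\bar\partial|z|^2
\quad\text{on }\widehat L\cap gS.
\end{equation}
In particular, $\varrho$ is proper on $\widehat L$. For $y\in\widehat L$ and $g\in G$ we also get
\begin{equation}\label{e:rho2}
|g|\le\varrho(y)+\varrho(gy)+2C_0,\qquad
\varrho(y)\le\varrho(gy)+|g|+2C_0.
\end{equation}

\emph{A local estimate.} We claim that each $p\in\tM$ has a neighborhood $B_p$ and a constant $C_p$ such that every $h\in\mathcal H$ has some lift satisfying
\begin{equation}\label{e:local}
\int_{B_p}\varrho\circ\hat h\le C_p.
\end{equation}
Identify a neighborhood of $p$ with a generic submanifold $\{\rho=0\}$ of $\bC^N$. By Tumanov's theorem \cite{T} (see also \cite[Chapter VIII]{BER}), there is a connected wedge
\[
\mathcal W=\{Z\in O:\rho(Z)\in\mathcal C\}
\]
to which all CR functions on that submanifold extend holomorphically, and continuously up to the edge. Here $O$ is a neighborhood of $p$ and $\mathcal C\subset\bR^d$ is a nonempty open cone. The extension is unique.

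Let $H\colon\mathcal W\to\bC^m$ be the extension of $h\in\mathcal H$. If a CR function $u$ omits a value $c$, then so does its extension, since $1/(u-c)$ extends too. Applying this to linear functions of $h$ gives $|H|\le R$. Moreover, entire functions vanishing on $X$ vanish on $H(\mathcal W)$. Thus $H(\mathcal W)\subset L$.

By genericity there is a real-analytic parametrization $\Theta(t,s)$ of $\tM$ near $p$, with $t\in\bR$ and $s\in\bR^{\dim M-1}$, such that $\Theta(0)=p$ and $d\rho(i\,\partial_t\Theta(0))\in\mathcal C$. Extend $\Theta$ holomorphically in $t$. If $\epsilon>0$ is small, then $\Theta(t,s)\in\mathcal W$ whenever $|t|\le\epsilon$, $|s|\le\epsilon$, and $\im t>0$. The mapping $F=H\circ\Theta$ is continuous on the contractible set
\[
\{|t|\le\epsilon,\ \im t\ge0,\ |s|\le\epsilon\}.
\]
Put $t_0=i\epsilon/2$, and take a lift $\widehat F$ of $F$ with $\widehat F(t_0,0)\in S$. Its restriction to real $t$ determines a lift $\hat h$.

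The Cauchy estimates bound $dH$, uniformly in $h$, on the compact subset $\{\Theta(t_0,s):|s|\le\epsilon\}$ of $\mathcal W$. By \eqref{e:rho1}, $\varrho(\widehat F(t_0,s))$ is then bounded uniformly in $h$ and $s$. Again by \eqref{e:rho1}, the function
\[
t\mapsto\varrho(\widehat F(t,s))+C_0\big(R^2-|F(t,s)|^2\big)
\]
is nonnegative and superharmonic on the half disc. Its integral over the segment $[-\epsilon/2,\epsilon/2]$ is therefore at most a constant times its value at $t_0$. Integrating in $s$, we obtain \eqref{e:local}.

\emph{Conclusion.} Fix $p_0\in\tM$, and choose the lifts $\hat h$ so that \eqref{e:local} holds at $p_0$. Suppose that the bound in (a) holds for these lifts on an open set $B$, and that $B_p$ meets $B$. For each $h$ there is $g_h\in G$ such that $g_h\circ\hat h$ satisfies \eqref{e:local} at $p$. Integrating the first inequality of \eqref{e:rho2} over $B\cap B_p$ bounds $|g_h|$ independently of $h$. The second inequality then gives the bound in (a) on $B_p$. Since $\tM$ is connected, (a) follows.

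For $\gamma\in\Gamma$, \eqref{e:rho2} gives
\[
|\hat h_*(\gamma)|\le\varrho(\hat h(x))+\varrho(\hat h(\gamma x))+2C_0.
\]
We integrate over $x\in B_{p_0}$ and use (a). This shows that $\hat h_*(\gamma)$ takes finitely many values as $h$ varies. Since $\Gamma$ is finitely generated, (b) follows.
\end{proof}

We shall apply Theorem \ref{t:tight} to envelopes of holomorphy. Let $U$ be a connected open subset of a Stein manifold. Its envelope is a connected Stein manifold $X$, containing $U$ as an open subset, to which every holomorphic function on $U$ extends \cite{R}. Every meromorphic function on $U$ also extends meromorphically to $X$ \cite{KS}. Part (a) of the next proposition is classical (cf.\ \cite{Ke}).

\begin{Pro}\label{p:env}
Let $U$ and $X$ be as above.

{\rm (a)} The homomorphism $\pi_1(U)\to\pi_1(X)$ is surjective.

{\rm (b)} Let $\mathcal F$ be a finite dimensional space of holomorphic functions on the universal covering of $U$, invariant under $\pi_1(U)$. Then the kernel of $\pi_1(U)\to\pi_1(X)$ acts trivially on $\mathcal F$.
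\end{Pro}

\begin{proof}
Let $X_1\to X$ be the connected covering associated with the image of $\pi_1(U)$. It has a section over $U$. Restrict a holomorphic function on $X_1$ to this section, extend it to $X$, and pull it back to $X_1$. By the identity theorem we recover the original function. A covering of a Stein manifold is Stein, so the holomorphic functions on $X_1$ separate points. Hence $X_1=X$, which proves (a).

For (b), we first note that every irreducible complex hypersurface $\Sigma_1\subset X$ meets $U$. Indeed, $X\setminus\Sigma_1$ is a connected Stein manifold, so it carries a holomorphic function that is unbounded near a point of $\Sigma_1$. If $U$ were contained in $X\setminus\Sigma_1$, this function would extend to $X$.

Let $u_1,\ldots,u_\nu$ be a basis of $\mathcal F$. Global holomorphic vector fields span each tangent space of $X$. Hence there are holomorphic differential operators $D_1,\ldots,D_\nu$ on $X$ such that the matrix $W=(D_iu_j)$ satisfies $\det W\not\equiv0$. A deck transformation multiplies $W$ on the right by the constant matrix through which it acts on $\mathcal F$. Therefore
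\[
\omega=dW\cdot W^{-1}
\]
is a single valued matrix of meromorphic $1$-forms on $U$, and $d\omega=\omega\wedge\omega$. Express $\omega$ in terms of the differentials of $\dim X$ generically independent holomorphic functions on $X$. The coefficients extend, so $\omega$ extends meromorphically to $X$.

Let $\Sigma$ be the polar hypersurface of the extension. The system $dV=\omega V$ is integrable on $X\setminus\Sigma$ and defines a monodromy representation of $\pi_1(X\setminus\Sigma)$. Each irreducible component of $\Sigma$ contains a point of $U$ at which $\Sigma$ is smooth. Near such a point a branch of $W$ is a single valued fundamental solution off $\Sigma$. Thus a small loop around any component has trivial monodromy. These loops normally generate the kernel of $\pi_1(X\setminus\Sigma)\to\pi_1(X)$.

Now let a loop in $U$ be contractible in $X$. After a small perturbation it avoids $\Sigma$, and it then has trivial monodromy. So it leaves $W$ unchanged, which means that it acts trivially on $\mathcal F$.
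\end{proof}

\section{Local automorphisms of finitely nondegenerate manifolds}\label{s:local}

Throughout this section, $M'$ is a compact CR manifold, finitely nondegenerate and of finite type. We denote its universal covering by $\tM'$ and the deck group by $\Gamma'$. By a \emph{local automorphism} we mean a CR diffeomorphism between open subsets. An \emph{infinitesimal automorphism} is a real-analytic vector field whose flow consists of local automorphisms. Let $\fg$ be the Lie algebra of infinitesimal automorphisms of $\tM'$, and let $\fz$ be its center.

Elements of $\fg$ need not be complete, as is shown by the spherical hypersurfaces of Burns and Shnider \cite{BS}. The aim of this section is the following criterion.

\begin{Thm}\label{t:complete}
Let $\Gamma_0\subset\Gamma'$ be a subgroup of finite index, and put
\[
\fc=\{Y\in\fg:\gamma_*Y-Y\in\fz\text{ for all }\gamma\in\Gamma_0\}.
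\]
Let $Y_t$, $0\le t\le1$, be a piecewise continuous curve in $\fc$. Then the flow of the time dependent vector field $Y_t$ is defined on all of $\tM'$ for $0\le t\le1$, and it consists of CR automorphisms.
\end{Thm}

Let $G^k$ be the manifold of invertible $k$-jets of mappings $M'\to M'$. We shall use the complete system of Kim and Zaitsev, whose construction is based on the iterated Segre mappings (cf.\ \cite{BER2}). The following statement is contained in \cite[Theorem 2.1 and the remark after it, and Theorem 1.7]{KZ}. These results apply because the type and the order of nondegeneracy are bounded on the compact manifold $M'$.

\begin{Thm}[\cite{KZ}]\label{t:KZ}
There are integers $s>r\ge1$ with the following properties.

{\rm (i)} Let $E\subset G^s$ be the set of jets $j^s_x\phi$ such that $\phi$ satisfies the CR equations at $x$ to order $s-1$. Two elements of $E$ with the same $r$-jet have the same $(r+1)$-jet.

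{\rm (ii)} Near any point of $G^r$ there is a real-analytic mapping $\Phi$ into $G^{r+1}$ such that $j_x^{r+1}\phi=\Phi(j^r_x\phi)$ for every local automorphism $\phi$ whose jet $j^r_x\phi$ lies in the domain of $\Phi$.
\end{Thm}

Let $P\subset G^r$ be the set of $r$-jets of local automorphisms. Fix $\Lambda_0\in G^r$ with source $p$, and integrate the system in (ii) along line segments in a chart. This gives a ball $V$ around $p$, a neighborhood $\Omega$ of $\Lambda_0$, and a real-analytic mapping $\Psi\colon V\times\Omega\to M'$ such that
\begin{equation}\label{e:param}
\phi(x)=\Psi(x,j^r_q\phi)\qquad\text{for $x$ near $q$}
\end{equation}
whenever $\phi$ is a local automorphism with $j^r_q\phi\in\Omega$. By analytic continuation, $\Psi(\cdot,\Lambda)$ is CR on all of $V$ for $\Lambda\in P\cap\Omega$. We record three consequences.

First, $P$ is closed in $G^r$, and germs of local automorphisms may be identified with the points of $P$.

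Second, apply \eqref{e:param}, with $\Lambda_0$ the jet of the identity, to the flow of a germ of an infinitesimal automorphism at a point $q$ near $p$. Differentiating in time, we see that the germ is determined by its $r$-jet and extends to $V$. Thus these germs form a locally constant sheaf of finite rank. In particular, $\dim\fg<\infty$, and every such germ on $\tM'$ extends to a unique element of $\fg$. Consequently each germ $\phi$ of a local automorphism of $\tM'$ induces a Lie algebra automorphism $\phi_*$ of $\fg$.

Third, let $\phi_t$ be germs of local automorphisms of $\tM'$ at a fixed point $q$ whose $r$-jets form a piecewise $C^1$ path. By \eqref{e:param}, the $\phi_t$ are defined on a common neighborhood of $q$ and depend on $t$ in a piecewise $C^1$ way. Their velocity is a piecewise continuous curve $Y_t\in\fg$:
\begin{equation}\label{e:vel}
\frac{d}{dt}\phi_t=Y_t\circ\phi_t,\qquad
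\frac{d}{dt}\phi_{t*}=-\ad Y_t\circ\phi_{t*}.
\end{equation}

We shall also need to control $P$ near infinity in the jet bundle. By \emph{definable} we mean definable in the o-minimal structure $\bR_{\rm an}$ of globally subanalytic sets; see \cite{DM}. A finite atlas of relatively compact analytic charts makes $M'$ and $G^k$ definable manifolds. Definable sets are stable under Boolean operations, projections, and closure. Each of them is a finite disjoint union of definable analytic submanifolds on which a given definable mapping is analytic. Each has finitely many connected components, and two points of a component are joined in it by a piecewise $C^1$ path.

\begin{Lem}\label{l:def}
The set $P$ is definable.
\end{Lem}

\begin{proof}
The set $E$ of Theorem \ref{t:KZ} is given by equations that are polynomial in the derivatives, with coefficients analytic in the source and the target. Hence $E$ is definable, and so is its projection $E_0\subset G^r$, which contains $P$.

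For $\Lambda\in E_0$, choose $\phi$ with $j^s_x\phi\in E$ and $j^r_x\phi=\Lambda$. Let $\Delta_\Lambda\subset T_\Lambda G^r$ be the tangent space of the submanifold $y\mapsto j^r_y\phi$. It depends only on $j_x^{r+1}\phi$. By Theorem \ref{t:KZ}(i), $\Lambda\mapsto\Delta_\Lambda$ is therefore a well defined definable mapping.

We partition $E_0$ into finitely many definable analytic submanifolds $\Sigma$, on which $\Delta$ is analytic, with two further properties. The inclusion $\Delta_\Lambda\subset T_\Lambda\Sigma$ holds at every point of $\Sigma$ or at none. In the first case, the Frobenius tensor of the distribution $\Delta$ on $\Sigma$ vanishes at every point or at none. Such a partition exists by induction on the dimension: on a given submanifold each condition defines a definable subset, and the boundary of this subset has smaller dimension.

Call $\Sigma$ \emph{good} if $\Delta$ is tangent to $\Sigma$ and involutive. The leaves of $\Delta$ in a good $\Sigma$ are integral manifolds of the contact system of $G^r$, and they project locally diffeomorphically to the source. Locally they have the form $y\mapsto j_y^r\phi$ with $\phi$ real-analytic. Since these jets lie in $E_0$, the mapping $\phi$ is CR. Thus $\Sigma\subset P$.

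Conversely, let $\phi$ be a local automorphism. The finitely many sets $\{y:j^r_y\phi\in\Sigma\}$ are locally closed and cover the domain of $\phi$, so the union of their interiors is dense. If one of them has interior points, the corresponding $\Sigma$ contains an integral manifold of $\Delta$ of dimension $\dim M'$, and so it is good. As $P$ is closed, we conclude that $P$ is the closure in $G^r$ of the union of the good $\Sigma$.
\end{proof}

Let $q\in\tM'$, and let $A\subset\tM'$ be a small closed coordinate ball. We denote by $P(q,A)$ the set of germs $\phi$ of local automorphisms of $\tM'$ at $q$ with $\phi(q)\in A$. By Lemma \ref{l:def}, this set is definable. The mapping
\begin{equation}\label{e:Ad}
P(q,A)\ni\phi\mapsto\phi_*\in GL(\fg)
\end{equation}
is definable as well. Indeed, $\phi_*Y$ is the unique element of $\fg$ whose $r$-jet at $\phi(q)$ is the transform of $j_q^rY$ by $j^{r+1}_q\phi$.

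Fix a Riemannian metric on $M'$ and a norm on the bundle of $r$-jets of vector fields on $M'$, and lift both to $\tM'$. Let $\|Y\|_p$ be the norm of the $r$-jet of $Y\in\fg$ at $p\in\tM'$. This is a norm on $\fg$ that depends continuously on $p$, and
\[
\|\gamma_*Y\|_{\gamma p}=\|Y\|_p,\qquad\gamma\in\Gamma'.
\]
Let $\mathcal O_p$ be the set of points that can be reached from $p$ along trajectories of piecewise continuous curves in $\fg$.

\begin{Lem}\label{l:center}
For each $p\in\tM'$ there is a constant $C$ such that
\[
C^{-1}\|Z\|_p\le\|Z\|_{p'}\le C\|Z\|_p,\qquad Z\in\fz,\quad p'\in\mathcal O_p.
\]
\end{Lem}

\begin{proof}
Choose finitely many balls $A_i$ as above whose $\Gamma'$-translates cover $\tM'$. Every $\phi_*$ preserves $\fz$. By \eqref{e:vel}, the restriction $\phi_*|_{\fz}$ is constant on each connected component of $P(p,A_i)$. These restrictions therefore form a finite set $\mathcal S\subset GL(\fz)$.

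Let $p'\in\mathcal O_p$, and let $\psi$ be the germ at $p$ of a flow that carries $p$ to $p'$. By \eqref{e:vel}, $\psi_*$ is the identity on $\fz$. Choose $\gamma\in\Gamma'$ with $\gamma p'\in\bigcup A_i$. Then $\gamma_*|_{\fz}=(\gamma\circ\psi)_*|_{\fz}$ belongs to $\mathcal S$. Since $\|Z\|_{p'}=\|\gamma_*Z\|_{\gamma p'}$ and $\bigcup A_i$ is compact, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:complete}]
Let $p(t)$ be a trajectory of $Y_t$ with $p(0)=p$, and let $\ell(t)$ be its length up to time $t$. We claim that
\begin{equation}\label{e:linear}
\|Y\|_{p(t)}\le C\,(1+\ell(t))\,\|Y\|_p,\qquad Y\in\fc.
\end{equation}
Here and below, the constants are independent of $t$ and $Y$.

Since $\Gamma_0$ acts cocompactly, there is $\delta$ such that every point of $\tM'$ is within distance $\delta$ of $\Gamma_0p$. Let $j$ be the integer part of $\ell(t)$. For $0\le i\le j$, let $p_i$ be the point of the trajectory at arc length $i$. Choose $\gamma_i\in\Gamma_0$, with $\gamma_0=1$, such that $\gamma_ip$ is within distance $\delta$ of $p_i$. The elements $\beta_i=\gamma_i^{-1}\gamma_{i+1}$ move $p$ by at most $2\delta+1$, so they lie in a fixed finite set.

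Let $Y\in\fc$ with $\|Y\|_p=1$. For $i<j$, the field
\[
Z_i=\gamma_{i+1*}Y-\gamma_{i*}Y=\gamma_{i*}(\beta_{i*}Y-Y)
\]
belongs to $\fz$, and
\[
\|Z_i\|_{p_i}=\|\beta_{i*}Y-Y\|_{\gamma_i^{-1}p_i}\le C.
\]
Both $p_i$ and $p(t)$ lie in $\mathcal O_p$, so Lemma \ref{l:center} gives $\|Z_i\|_{p(t)}\le C$. We also have $\|\gamma_{j*}Y\|_{p(t)}=\|Y\|_{\gamma_j^{-1}p(t)}\le C$. Since $Y=\gamma_{j*}Y-\sum_{i<j}Z_i$, this proves \eqref{e:linear}.

Applying \eqref{e:linear} to $Y_t$ gives $\ell'\le C(1+\ell)$. The trajectory thus has bounded length. The metric of $\tM'$ is complete, so the trajectory exists for $0\le t\le1$. The same argument applies backward in time. Hence the flow consists of diffeomorphisms of $\tM'$, and they are real-analytic and CR because $Y_t\in\fg$.
\end{proof}

\section{Finiteness of dominant CR mappings}\label{s:main}

In this section $M$ and $M'$ are as in Theorem \ref{t:finite}, and we keep the notation of Sections \ref{s:stein} and \ref{s:local}. A lift $\tilde h\colon\tM\to\tM'$ of a dominant mapping $h$ determines a homomorphism $\tilde h_*\colon\Gamma\to\Gamma'$. Its image has finite index, by Lemma \ref{l:degree} applied to the induced mapping $M\to\tM'/\tilde h_*(\Gamma)$.

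Let us call two dominant mappings $h_1,h_2$ \emph{equivalent} if they have lifts such that
\begin{equation}\label{e:equiv}
\tilde h_2=b\circ\tilde h_1\ \text{ for some }b\in\Aut(\tM'),\qquad
\tilde h_{1*}(\Gamma)=\tilde h_{2*}(\Gamma).
\end{equation}
Composing both lifts with one element of $\Gamma'$ preserves these conditions. The lift $\tilde h_1$ may therefore be prescribed, and \eqref{e:equiv} defines an equivalence relation.

\begin{Thm}\label{t:main}
The dominant CR mappings $M\to M'$ form finitely many equivalence classes.
\end{Thm}

We write $\Ad\colon\Gamma'\to GL(\fg)$ for the monodromy representation $\gamma\mapsto\gamma_*$. The generic embedding of $M'$ enters the proof through the following lemma.

\begin{Lem}\label{l:X}
There is a connected Stein manifold $X$ containing $M'$ as a generic submanifold such that $\Gamma'=\pi_1(M')\to G=\pi_1(X)$ is surjective and $\Ad$ factors through $G$.
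\end{Lem}

\begin{proof}
Let $X_0$ be the given Stein manifold containing $M'$, and let $(z_1,\ldots,z_m)$ be a holomorphic embedding of $X_0$ into $\bC^m$. The functions $Yz_i$, with $Y\in\fg$, are real-analytic CR functions on $\tM'$. Their complex span $\mathcal F$ is finite dimensional and invariant under $\Gamma'$.

Since $M'$ is generic, the elements of $\mathcal F$ have unique local holomorphic extensions. By finite dimensionality, these exist on balls of a uniform radius centered at the points of a compact fundamental set. By invariance, the same radius serves at all points of $\tM'$. Hence, for a thin tubular neighborhood $U$ of $M'$ in $X_0$, all elements of $\mathcal F$ extend to the universal covering of $U$.

Let $X$ be the envelope of holomorphy of $U$. By Proposition \ref{p:env}, $\Gamma'\to G$ is surjective, and every $\gamma$ in its kernel fixes the functions $Yz_i$. Thus $(\gamma_*Y)z_i=Yz_i$ for all $i$, which means that $\gamma_*Y=Y$.
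\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
It suffices to show that any infinite sequence $h_1,h_2,\ldots$ of dominant mappings has two equivalent terms. We shall pass to subsequences several times.

\emph{Step 1. Choice of lifts.} Take $X$ as in Lemma \ref{l:X}. Since $\Gamma'\to G$ is onto, the preimage $\widehat{M}'$ of $M'$ in $\widehat X$ is connected, and it is covered by $\tM'$. Let $\hat h_k\colon\tM\to\widehat{M}'$ be the lifts given by Theorem \ref{t:tight} with $K=M'$. By part (b) of that theorem, we may assume that $\hat h_{k*}$ does not depend on $k$.

By part (a) and Fatou's lemma, $\liminf_k\varrho(\hat h_k(x))<\infty$ for almost every $x\in\tM$. The critical set of each $\hat h_k$ has measure zero. We may thus fix such an $x$ at which all the $\hat h_k$ are local diffeomorphisms. Since $\varrho$ is proper on $\widehat{M}'$, we may assume that $\hat h_k(x)$ converges. We can then lift $\hat h_k$ further to $\tilde h_k\colon\tM\to\tM'$ in such a way that, after dropping finitely many terms, all the points $\tilde h_k(x)$ lie in one small closed coordinate ball $A$. By Lemma \ref{l:X}, the representation
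\begin{equation}\label{e:sigma}
\sigma=\Ad\circ\,\tilde h_{k*}\colon\Gamma\to GL(\fg)
\end{equation}
is independent of $k$. Put $\Gamma_k=\tilde h_{k*}(\Gamma)$.

\emph{Step 2. The germs commute with the monodromy.} Let $q=\tilde h_1(x)$. Using the local inverse of $\tilde h_1$ that sends $q$ to $x$, define
\[
\phi_k=\tilde h_k\circ\tilde h_1^{-1}\in P(q,A).
\]
We claim that $\phi_{k*}$ commutes with $\sigma(\gamma)$ for every $\gamma\in\Gamma$.

For $Y\in\fg$, the pullback $\tilde h_k^*Y$ is a vector field defined off the critical set of $\tilde h_k$. Near $x$ we have
\begin{equation}\label{e:pull}
\tilde h_k^*(\phi_{k*}Y)=\tilde h_1^*Y.
\end{equation}
After multiplication by the two Jacobians, this is an identity between real-analytic sections of a vector bundle over the connected manifold $\tM$. Hence \eqref{e:pull} holds wherever both sides are defined. By \eqref{e:sigma}, we have $\gamma_*\tilde h_k^*Y=\tilde h_k^*(\sigma(\gamma)Y)$ for all $k$. Applying $\gamma_*$ to \eqref{e:pull}, we get
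\[
\tilde h_k^*(\sigma(\gamma)\phi_{k*}Y)=\tilde h_1^*(\sigma(\gamma)Y)
=\tilde h_k^*(\phi_{k*}\sigma(\gamma)Y),
\]
and the claim follows.

\emph{Step 3. Joining the mappings by a flow.} Because \eqref{e:Ad} is definable, so is the set
\[
P_\sigma=\{\phi\in P(q,A):\phi_*\text{ commutes with }\sigma(\Gamma)\}.
\]
It has finitely many connected components, so one component contains $\phi_k$ for all $k$ in an infinite set $I$.

Let $k,l\in I$, and join $\phi_k$ to $\phi_l$ by a piecewise $C^1$ path $\psi_t$ in $P_\sigma$, $0\le t\le1$. Let $Y_t\in\fg$ be its velocity. By \eqref{e:vel}, $\ad Y_t$ commutes with each $\sigma(\gamma)$. Hence
\[
\ad(\sigma(\gamma)Y_t)=\sigma(\gamma)\circ\ad Y_t\circ\sigma(\gamma)^{-1}=\ad Y_t,
\]
that is, $\sigma(\gamma)Y_t-Y_t\in\fz$. We may therefore apply Theorem \ref{t:complete} with $\Gamma_0=\Gamma_k$. Let $b\in\Aut(\tM')$ be the time one map of the flow of $Y_t$. By uniqueness for ordinary differential equations, $b\circ\phi_k=\phi_l$ near $q$. Analytic continuation gives
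\begin{equation}\label{e:b}
\tilde h_l=b\circ\tilde h_k\ \text{ on }\tM,\qquad
\tilde h_{l*}(\gamma)=b\,\tilde h_{k*}(\gamma)\,b^{-1}\ \text{ for }\gamma\in\Gamma.
\end{equation}

\emph{Step 4. The index is unchanged.} Let $\Gamma''\subset\Gamma'$ be the kernel of $\Ad$. Its elements preserve every $Y_t$, so they commute with $b$. By \eqref{e:sigma} and \eqref{e:b},
\[
\Gamma''\cap\Gamma_l=\tilde h_{l*}(\ker\sigma)=\tilde h_{k*}(\ker\sigma)=\Gamma''\cap\Gamma_k.
\]
Moreover, $\Ad(\Gamma_l)=\sigma(\Gamma)=\Ad(\Gamma_k)$. It follows that
\[
[\Gamma':\Gamma_k]=[\Ad(\Gamma'):\sigma(\Gamma)]\cdot[\Gamma'':\Gamma''\cap\Gamma_k]
\]
is the same for all $k\in I$.

The finitely generated group $\Gamma'$ has only finitely many subgroups of a given finite index. Hence $\Gamma_k=\Gamma_l$ for two distinct $k,l\in I$. By \eqref{e:b}, the mappings $h_k$ and $h_l$ are equivalent.
\end{proof}

\section{Proofs of Theorems \ref{t:alex}, \ref{t:finite}, \ref{t:pi1}, and closing remarks}\label{s:last}

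Theorem \ref{t:pi1} is contained in Theorem \ref{t:tight}(b).

For Theorem \ref{t:finite}, choose a representative $h_i$ of each of the finitely many classes in Theorem \ref{t:main}, together with a lift $\tilde h_i$. Put $\Gamma_i=\tilde h_{i*}(\Gamma)$ and $M_i=\tM'/\Gamma_i$. Let $\pi_i\colon M_i\to M'$ be the natural finite covering, and let $g_i\colon M\to M_i$ be induced by $\tilde h_i$. A mapping $h$ equivalent to $h_i$ has a lift $b\circ\tilde h_i$ with $b\Gamma_ib^{-1}=\Gamma_i$. Then $b$ descends to some $a\in\Aut(M_i)$, and $h=\pi_i\circ a\circ g_i$. In particular, $\deg h=\deg h_i$.

For Theorem \ref{t:alex}, apply Theorem \ref{t:finite} with $M'=M$ to the iterates of $f$. The numbers $\deg f^k=(\deg f)^k$ are bounded, so $\deg f=1$. By Theorem \ref{t:cover}, $f$ is a local CR diffeomorphism. Every value of $f$ is therefore regular and has exactly one preimage, so $f$ is an automorphism. \qed

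\medskip

Theorem \ref{t:alex} also holds for $C^\infty$ CR mappings that are finite at every point in the sense of \cite{ER}. Such a mapping is a local diffeomorphism by \cite[Theorem 6.5]{ER}. It is then real-analytic, since the analytic system of Theorem \ref{t:KZ}(ii) is also satisfied by $C^\infty$ local CR diffeomorphisms \cite[Theorem 1.7]{KZ}.

The following examples show the role of the hypotheses.

\begin{Ex}
Let $C\subset\bR^N$, $N\ge2$, be a real-analytic embedded circle not contained in a hyperplane, and put
\[
M=\{z\in(\bC^*)^N:(\log|z_1|,\ldots,\log|z_N|)\in C\}.
\]
This is a generic submanifold of codimension $N-1$, locally equivalent to the tube over $C$. It is of finite type and finitely nondegenerate. Being a torus, it has topological self-coverings of every degree. By Theorem \ref{t:alex}, none of degree greater than one is CR.
\end{Ex}

\begin{Ex}
Genericity cannot be dropped from Theorem \ref{t:alex}. Let $M$ be the quotient of $\{\im w=|z|^2\}\subset\bC^2$ by the group of mappings
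\[
(z,w)\mapsto(z+a,\ w+2i\bar az+i|a|^2+c),\qquad a\in\bZ[i],\ c\in\bZ.
\]
This compact manifold is locally equivalent to the sphere. It is the circle bundle of a negative line bundle over an elliptic curve, so theta functions embed it as a CR submanifold of some $\bC^m$. The dilation $(z,w)\mapsto(2z,4w)$ induces a CR self-covering of $M$ of degree $16$. Thus ``covering'' cannot be improved to ``automorphism'' in Theorem \ref{t:cover}.
\end{Ex}

\begin{Ex}
The generic submanifold $S^1\times S^3\subset\bC^3$ is finitely nondegenerate but not of finite type, and it has the self-map $(z_1^2,z_2,z_3)$ of degree two. The manifold $S^3\times S^3\subset\bC^4$ satisfies the hypotheses of Theorem \ref{t:alex} and has the self-map $(p,q)\mapsto(p,p)$, so ``dominant'' cannot be weakened to ``nonconstant''. Finally, $\mathbb P^1\times S^3$ is of finite type and has branched dominant self-maps, so essential finiteness cannot be omitted from Theorem \ref{t:cover}.
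\end{Ex}

We end with two problems that our method leaves open. Near a point that is not finitely nondegenerate, infinitesimal automorphisms may acquire poles, as they do on $|z_1|^2+|z_2|^4=1$. The flows used in Section \ref{s:main} need then not be complete.

\medskip
{\bf Question 1.} \emph{Does Theorem \ref{t:alex} hold for every compact real-analytic generic submanifold of finite type in a Stein manifold?}
\medskip

By Theorem \ref{t:cover}, the answer is affirmative unless $\pi_1(M)$ is isomorphic to one of its own proper subgroups of finite index. The second problem concerns the automorphisms that remain in Theorem \ref{t:finite}. The group $\Aut(M)$ is known to be a Lie group \cite{KZ}, \cite{LMZ}.

\medskip
{\bf Question 2.} \emph{If $M$ is as in Theorem \ref{t:alex}, does $\Aut(M)$ have finitely many connected components?}

\begin{thebibliography}{BER99b}

\bibitem[A77]{A} H. Alexander, \emph{Proper holomorphic mappings in $\bC^n$}, Indiana Univ. Math. J. {\bf 26} (1977), 137--146.

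\bibitem[BER99a]{BER} M. S. Baouendi, P. Ebenfelt, and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Math. Series 47, Princeton Univ. Press, 1999.

\bibitem[BER99b]{BER2} M. S. Baouendi, P. Ebenfelt, and L. P. Rothschild, \emph{Rational dependence of smooth and analytic CR mappings on their jets}, Math. Ann. {\bf 315} (1999), 205--249.

\bibitem[BR93]{BR} M. S. Baouendi and L. P. Rothschild, \emph{A generalized complex Hopf lemma and its applications to CR mappings}, Invent. Math. {\bf 111} (1993), 331--348.

\bibitem[BB82]{BB} E. Bedford and S. Bell, \emph{Proper self-maps of weakly pseudoconvex domains}, Math. Ann. {\bf 261} (1982), 47--49.

\bibitem[BS76]{BS} D. Burns and S. Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. {\bf 33} (1976), 223--246.

\bibitem[DF78]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. {\bf 107} (1978), 371--384.

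\bibitem[DM96]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

\bibitem[ER06]{ER} P. Ebenfelt and L. P. Rothschild, \emph{Transversality of CR mappings}, Amer. J. Math. {\bf 128} (2006), 1313--1343. Numbering as in arXiv:math/0410445.

\bibitem[ES12]{ES} P. Ebenfelt and D. N. Son, \emph{CR transversality of holomorphic mappings between generic submanifolds in complex spaces}, Proc. Amer. Math. Soc. {\bf 140} (2012), 1729--1738; arXiv:1006.0541.

\bibitem[G88]{G} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours 33, Hermann, 1988, 65--139.

\bibitem[KS67]{KS} J. Kajiwara and E. Sakai, \emph{Generalization of Levi--Oka's theorem concerning meromorphic functions}, Nagoya Math. J. {\bf 29} (1967), 75--84.

\bibitem[Ke61]{Ke} H. Kerner, \emph{\"Uberlagerungen und Holomorphieh\"ullen}, Math. Ann. {\bf 144} (1961), 126--134.

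\bibitem[KZ05]{KZ} S.-Y. Kim and D. Zaitsev, \emph{Equivalence and embedding problems for CR-structures of any codimension}, Topology {\bf 44} (2005), 557--584. Numbering as in arXiv:math/0108093.

\bibitem[KO75]{KO} S. Kobayashi and T. Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. {\bf 31} (1975), 7--16.

\bibitem[LMZ08]{LMZ} B. Lamel, N. Mir, and D. Zaitsev, \emph{Lie group structures on automorphism groups of real-analytic CR manifolds}, Amer. J. Math. {\bf 130} (2008), 1709--1726.

\bibitem[NS05]{NS} S. Nemirovski and R. Shafikov, \emph{Uniformization of strictly pseudoconvex domains.~I}, Izv. Math. {\bf 69} (2005), 1189--1202.

\bibitem[P78]{P} S. I. Pinchuk, \emph{Proper holomorphic mappings of strictly pseudoconvex domains}, Dokl. Akad. Nauk SSSR {\bf 241} (1978), 30--33.

\bibitem[R63]{R} H. Rossi, \emph{On envelopes of holomorphy}, Comm. Pure Appl. Math. {\bf 16} (1963), 9--17.

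\bibitem[T88]{T} A. E. Tumanov, \emph{Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. {\bf 136} (1988), 128--139.

\bibitem[TH83]{TH} A. E. Tumanov and G. M. Henkin, \emph{Local characterization of holomorphic automorphisms of Siegel domains}, Funct. Anal. Appl. {\bf 17} (1983), 285--294.

\end{thebibliography}

\end{document}
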